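\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand\eps{\varepsilon}
\newcommand\cS{\mathcal S}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cX{\mathcal X}
\newcommand\pr{\mathrm P}
\newcommand\Erw{\mathrm E}

\title{\bf On the running time of the Metropolis process on random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a sparse random graph of large average degree $d$ the greedy algorithm finds an independent set of size about $\ell=n\ln(d)/d$, while the optimum is about $2\ell$. The Metropolis process is known to be slow at passing $(1+\eps)\ell$ from \emph{some} initial state. Jerrum, and later Coja-Oghlan and Efthymiou, conjectured that the empty set is such a state. We prove this and determine the exponential rate. At fugacity $\lambda=d^\beta$ the time to get from the empty set to size $(1+\eps)\ell$ is
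\[
\exp\Big[(1+o_d(1))\,\Phi(\eps,\beta)\,\frac{n\ln^2d}{d}\Big],\qquad
\Phi(\eps,\beta)=\begin{cases}(\eps^2+\beta^2)/2&\mbox{if }\beta\le\eps,\\ \beta\eps&\mbox{if }\beta\geq\eps.\end{cases}
\]
This holds with high probability for $0\le\beta\le(\ln d)^{1/3}$, and in expectation for all $\beta\geq0$. No cooling schedule for simulated annealing has a smaller expected running time, on this scale, than the constant schedule $\lambda=1$. We also determine the exponential rate of the mixing time. The results hold at all densities up to $G(n,1/2)$. They rest on two structural theorems: just below size $\ell$ the space of independent sets has no significant bottleneck, and just above it \emph{every} cluster has negligible entropy.
\end{abstract}

\section{Introduction and Results}

\subsection{Local search and the greedy barrier}

The largest independent set of a random graph is about twice as large as the one found by the greedy algorithm~\cite{BE,Frieze,GM}. Karp~\cite{Karp} asked in 1976 whether an efficient algorithm can improve on greedy by a constant factor, and the question is still open. The first candidates that come to mind are the Metropolis process and simulated annealing. They add vertices as the greedy algorithm does, but they may also take a decision back.

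Jerrum~\cite{Jerrum} proved that on dense random graphs there exists an initial state from which the Metropolis process needs superpolynomial expected time to beat greedy. For bounded average degree, Coja-Oghlan and Efthymiou~\cite{CE} proved that the space of independent sets shatters at the greedy size, and deduced that the mixing time is exponential. Both papers point out that such results do not describe the algorithm as it is run. A bottleneck shows that some states are hard to leave, but it does not show that a process started from the empty set ever enters one of them. Both papers conjecture that the empty set is a bad initial state. Jerrum also asked about simulated annealing.

The purpose of this paper is to follow the process from the empty set over exponentially long times. We obtain upper and lower bounds on its running time whose exponents agree to leading order. They show that, on this scale, lowering the temperature only makes the search slower.

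\subsection{Results}

We work with $G=G(n,p)$ and set $d=np$. Throughout, $d_0\le d\le n/2$ for a large constant $d_0$. The case of main interest is that $d$ is fixed, but $d$ may depend on $n$. A property holds \emph{with high probability} (w.h.p.) if the probability that $G$ has it tends to one as $n\to\infty$. Put
\[
q=-\ln(1-p),\qquad L=\ln d,\qquad \ell=L/q,\qquad N=\ell L,\qquad \delta=L^{-2/5}.
\]
Thus $\ell$ is the greedy size, and $\delta\to0$ as $d$ grows. For fixed $d$ we have $\ell\sim n\ln(d)/d$ and $N\sim n\ln^2(d)/d$. For $p=1/2$ we have $\ell\sim\log_2n$ and $e^N=n^{(1+o(1))\log_2n}$.

Let $\Omega$ be the set of all independent sets of $G$, and let $\cS_k$ consist of those of size $k$. For $0<\eps<1$ there are about $\exp[(1-\eps^2)N/2]$ independent sets of size $(1+\eps)\ell$. So $N$ is the scale on which entropies are measured, and factors $e^{O(\delta N)}$ are negligible. For $\sigma,\tau\in\Omega$ we write $\sigma\to\tau$ if $\tau$ is obtained from $\sigma$ by adding one vertex.

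It was shown in~\cite{CE} that the independent sets of a given size below $\ell$ are connected by local moves. Our first result is a quantitative counterpart. It says that a walk which may descend to just below size $\ell$ meets no significant bottleneck.

\begin{theorem}\label{thm:expansion}
There are absolute constants $C,d_0$ such that w.h.p.\ the following holds. For every $f:\Omega\to\mathbb R$ there is a number $\bar f$ such that for all $j$,
\[
\sum_{\sigma\in\cS_j}(f(\sigma)-\bar f)^2\le e^{C\delta N}
\sum_{\substack{\sigma\to\tau\\ |\sigma|\geq\min\{j,(1-4\delta)\ell\}}}(f(\sigma)-f(\tau))^2 .
\]
\end{theorem}

Just above size $\ell$ the situation is the opposite.

\begin{definition}
Join two independent sets of size at least $(1+4\delta)\ell$ if their Hamming distance is at most $\delta\ell$. The connected components of the resulting graph are called {\bf clusters}.
\end{definition}

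\begin{theorem}\label{thm:clusters}
There is an absolute constant $d_0$ such that w.h.p.\ every cluster has at most $e^{2\delta N}$ members.
\end{theorem}

The shattering theorem of~\cite{CE} splits $\cS_k$ into parts that each hold an exponentially small \emph{fraction} of it. Theorem~\ref{thm:clusters} shows that no cluster, however atypical, has significant entropy.

We turn to the dynamics. In one step of the \emph{Metropolis process} with fugacity $\lambda\geq1$, a vertex $v$ is drawn uniformly at random. If $v$ belongs to the current set $X_t$, it is deleted with probability $1/\lambda$. If $v$ neither belongs to $X_t$ nor has a neighbour there, it is inserted. In all other cases $X_{t+1}=X_t$. We denote the transition matrix by $P_\lambda$. It is reversible with respect to the weights $\lambda^{|\sigma|}$. Unless stated otherwise $X_0=\emptyset$. Let
\[
T_\eps=\min\{t:|X_t|\geq(1+\eps)\ell\}.
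\]
The symbols $\pr$ and $\Erw$ refer to the randomness of the process on a given graph. For $\beta\geq0$ define
\begin{equation}\label{eq:Phi}
\Phi(\eps,\beta)=\max_{0\le x\le\eps}\Big(\frac{\eps^2-x^2}2+\beta x\Big)
=\begin{cases}(\eps^2+\beta^2)/2&\mbox{if }\beta\le\eps,\\ \beta\eps&\mbox{if }\beta\geq\eps,\end{cases}
\end{equation}
and let $\Lambda=\exp(L^{4/3})$. This is our main result.

\begin{theorem}\label{thm:main}
For any $0<\eps<1$ and $\eta>0$ there is $d_0$ such that w.h.p.\ the following holds for all $\beta\geq0$ and $\lambda=d^\beta$.
\begin{enumerate}
\item If $\lambda\le\Lambda$, that is, if $\beta\le L^{1/3}$, then with probability $1-o(1)$,
\[
(1-\eta)\Phi(\eps,\beta)N\le\ln T_\eps\le(1+\eta)\Phi(\eps,\beta)N .
\]
\item For every $\beta\geq0$, the same two bounds hold for $\ln\Erw[T_\eps]$.
\end{enumerate}
\end{theorem}

Formula~\eqref{eq:Phi} can be read as follows. The process enters clusters essentially at random. About one attempt in $e^{x^2N/2}$ leads to a cluster that reaches size $(1+x)\ell$, and such a cluster holds the process for $\lambda^{x\ell}=e^{\beta xN}$ steps. Success takes $e^{\eps^2N/2}$ attempts, and the maximum in~\eqref{eq:Phi} picks out the clusters in which most of the time is lost.

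A \emph{cooling schedule} is a sequence $1\le\lambda_0\le\lambda_1\le\cdots$. It may depend on $G$ in any way, but not on the run of the process. \emph{Simulated annealing} uses $P_{\lambda_t}$ to get from $X_t$ to $X_{t+1}$.

\begin{theorem}\label{thm:annealing}
For any $0<\eps<1$ and $\eta>0$ there is $d_0$ such that w.h.p.\ the following holds for every cooling schedule.
\begin{enumerate}
\item If $\lambda_t\le\Lambda$, then $\pr[T_\eps\le t]\le t\exp[-(\eps^2/2-\eta)N]$.
\item With no bound on the fugacities, $\Erw[T_\eps]\geq\exp[(\eps^2/2-\eta)N]$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:main}, the exponent $\eps^2/2$ is attained by the constant schedule $\lambda=1$. As the first bound is linear in $t$, splitting the time between independent runs does not help either.

The same lower bound applies to far more general chains. They need not be reversible, and their moves may be designed with full knowledge of the graph. By the \emph{random greedy algorithm} we mean the procedure that keeps inserting a uniformly random admissible vertex until none is left.

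\begin{theorem}\label{thm:general}
For any $0<\eps<1$ and $\eta>0$ there is $d_0$ such that w.h.p.\ the following holds. Let $1\le\lambda\le\Lambda$, $\gamma\geq0$ and $H:\Omega\to[-\gamma N,\gamma N]$. Consider any Markov chain on $\Omega$, possibly inhomogeneous, each step of which preserves the weights $\lambda^{|\sigma|}e^{H(\sigma)}$ and changes at most $\delta\ell$ vertices. If it is started from the output of the random greedy algorithm, then for all $t$,
\[
\pr[T_\eps\le t]\le(t+1)\exp[-(\eps^2/2-2\gamma-\eta)N].
\]
\end{theorem}

Finally, let $T_{\rm mix}$ be the least $t$ such that, from every initial state, the law of the Metropolis process at time $t$ is within total variation distance $1/e$ of the stationary distribution. We identify the exponent in the lower bound $\exp(\Omega(n))$ of~\cite{CE}.

\begin{corollary}\label{cor:mixing}
For any $\eta>0$ there is $d_0$ such that w.h.p., for all $\beta\geq0$ and $\lambda=d^\beta$,
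\[
|\ln T_{\rm mix}-\beta N|\le\eta(1+\beta)N .
\]
\end{corollary}

\noindent{\bf Remark.}
The range $\lambda\le\Lambda$ goes well beyond the one considered in~\cite{CE}, which is essentially $0<\beta<1$. Already at $\beta=1$ the stationary distribution lives on sets of size $(2-o_d(1))\ell$. For $\lambda>\Lambda$, however, our lower bounds on $\Erw[T_\eps]$ come from events of small probability. If $d$ is bounded, we do not know the typical value of $T_\eps$ in that range.

For dense graphs more can be said. Replacing $\lambda_t$ by $\min\{\lambda_t,\Lambda\}$ alters each step with probability at most $1/\Lambda$. So the first bound of Theorem~\ref{thm:annealing} holds for every schedule once $t/\Lambda$ is added to it. On $G(n,1/2)$ we have $\Lambda=n^{\omega(1)}$, and hence every cooling schedule needs superpolynomial time with probability $1-o(1)$.

\subsection{Related work}

The closest earlier result is due to Chen, Mossel and Zadik~\cite{CMZ}, who study cliques in $G(n,1/2)$ with a planted clique. They show that the Metropolis process started from the empty clique needs superpolynomial time to beat greedy if $\ln\lambda=o(\ln n)$ or $\ln\lambda=\omega(\ln n)$. In our notation these are the limits $\beta\to0$ and $\beta\to\infty$. Their proof uses reversibility together with the fact that every small clique has about the expected number of extensions. Section~\ref{sec:spread} starts from the same two ingredients. For $\beta$ of order one they control the process only in a narrow window around size $\ell$, and it is Theorem~\ref{thm:clusters} that makes this window suffice.

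Chen, Mikulincer, Reichman and Wein~\cite{CMRW} prove lower bounds for the Metropolis process and for simulated annealing on specially constructed graphs. Coja-Oghlan, Haqshenas and Hetterich~\cite{CHH} show that Walksat, started at random, needs exponential time on random $k$-SAT formulas of sufficiently high density. For $G(n,d/n)$ with fixed $d$ we know of no earlier superpolynomial lower bound from the empty set. Nor do we know of an earlier determination of the exponent at any density.

A second line of work derives hardness from the overlap gap property. Gamarnik and Sudan~\cite{GS} introduced the method, and Rahman and Vir\'ag~\cite{RV} used it to prove that local algorithms cannot beat greedy. Wein~\cite{Wein} and Huang and Sellke~\cite{HS} extended this to low-degree polynomials. These results require the output to be stable under small changes of the graph, which is known for the Metropolis process only over short runs. The forbidden configuration in our proof of Theorem~\ref{thm:clusters} is Wein's. We look for it in a single graph and use its absence to count the members of a cluster. No stability of the dynamics is needed.

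The set through which the process must pass on its way to a large independent set is a version of Jerrum's gateways~\cite{Jerrum}. From~\cite{CE} we take the idea of deducing a lower bound on $|\cS_k|$ from the independence number. We also take from there the idea of connecting two independent sets by increasing their overlap with the help of auxiliary vertices. To prove Theorem~\ref{thm:expansion} we design such paths with small congestion, in the sense of Sinclair~\cite{Sinclair}.

Polynomial mixing is known at much smaller fugacities: see Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ} for $\lambda=O(d^{-1/2})$ on random regular graphs, and Schiller~\cite{Schiller} for $G(n,d/n)$. The picture behind~\eqref{eq:Phi} is that of Bouchaud's trap model of glassy dynamics~\cite{Bouchaud}.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects elementary properties of the random graph. In Section~\ref{sec:spread} we show that the law of the process stays spread out near size $\ell$ at all times. Theorems~\ref{thm:expansion} and~\ref{thm:clusters} are proved in Sections~\ref{sec:expansion} and~\ref{sec:clusters}. Section~\ref{sec:main} combines these three ingredients to prove Theorem~\ref{thm:main}. Sections~\ref{sec:annealing}, \ref{sec:general} and~\ref{sec:mixing} contain the proofs of Theorem~\ref{thm:annealing}, Theorem~\ref{thm:general} and Corollary~\ref{cor:mixing}.

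\section{Preliminaries and notation}\label{sec:prelim}

All inequalities are claimed for large $d_0$ and large $n$. The constants in $O(\cdot)$ are absolute, and we assume $\eta<1$. Since $p\le1/2$, we have $p\le q\le2p$ and $e^q\le2$. Therefore
\begin{equation}\label{eq:scales}
\frac dL\le\frac n\ell\le\frac{2d}L,\qquad \delta^2N=\ell L^{1/5},\qquad
\delta\ell\geq\ln^{3/5}(n/2),\qquad\delta N\geq\ln^{8/5}(n/2).
\end{equation}
In particular, any fixed power of $n$ is at most $e^{\delta N}$. We often use that a set of size at most $u$ has at most $(eu/a)^a$ subsets of size at most $a$, where $0<a\le u$. Define the integers
\[
b=\lfloor\delta\ell\rfloor,\qquad r=\lfloor(1-\delta)\ell/b\rfloor,\qquad k_0=rb,\qquad
k(x)=\lceil(1+x)\ell\rceil,\qquad k_1=k(4\delta).
\]
Then $(1-2\delta)\ell\le k_0\le(1-\delta)\ell$, $r\le2/\delta$ and $k_1-k_0\le7\delta\ell$.

For a set $S$ of vertices, independent or not, let $F(S)$ be the set of vertices outside $S$ that have no neighbour in $S$. Put $F_j=ne^{-qj}$. By~\eqref{eq:scales},
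\begin{equation}\label{eq:Fj}
F_j\geq nd^{\delta-1}\geq\ell d^\delta/L\geq L^2\ell\qquad\mbox{for }j\le k_0 .
\end{equation}

\begin{lemma}\label{lem:free}
W.h.p.\ every vertex set $S$ of size $j\le k_0$ satisfies $F_j/2\le|F(S)|\le2F_j$.
\end{lemma}
\begin{proof}
The variable $|F(S)|$ is binomial with mean $(1-j/n)F_j\in[0.9F_j,F_j]$. By the Chernoff bound and~\eqref{eq:Fj}, a given $S$ fails with probability at most $2e^{-F_j/20}\le e^{-2N}$. There are at most $(en/\ell)^\ell\le e^N$ sets $S$.
\end{proof}

\begin{lemma}\label{lem:upper}
W.h.p.\ $|\Omega|\le e^{N/2+\delta N}$, and $|\cS_j|\le\exp[(1-x^2)N/2]$ whenever $j\geq(1+x)\ell$ and $x\geq0$. In particular, no independent set has more than $2\ell$ vertices.
\end{lemma}
\begin{proof}
Write $j=(1+x)\ell$ with $x>-1$. By~\eqref{eq:scales}, the expectation of $|\cS_j|$ is
\[
\binom nj e^{-qj(j-1)/2}\le\Big(\frac{\ell}{ej}\Big)^jd^je^{-qj^2/2}=\Big(\frac{\ell}{ej}\Big)^j\exp[(1-x^2)N/2].
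\]
The factor $(\ell/ej)^j$ is always at most $e^\ell$, and it is at most $e^{-j}$ if $j\geq\ell$. Markov's inequality and a sum over $j$ give both assertions.
\end{proof}

We need one classical result. It is due to Frieze~\cite{Frieze} in the sparse case and to~\cite{BE,GM} in the dense case; see~\cite[Section~7.1]{JLR}.

\begin{theorem}\label{thm:alpha}
For any $\zeta>0$ there is $d_0$ such that if $np\geq d_0$ and $p\le1/2$, then w.h.p.\ $G(n,p)$ has an independent set of size at least $(2-\zeta)\ln(np)/q$.
\end{theorem}

For fixed $d$, a sharper form of the next lemma appears in~\cite{CE}.

\begin{lemma}\label{lem:lower}
For any $0<x<1$ and $\zeta>0$ there is $d_0$ such that w.h.p.
\[
|\cS_{k(x)}|\geq\exp[((1-x^2)/2-\zeta)N].
\]
\end{lemma}
\begin{proof}
We may assume that $\gamma=(1-x)/2-\zeta/4$ is positive. Let $n'=\lceil nd^{-\gamma}\rceil\geq\sqrt n$. Then $n'p\geq d^{1-\gamma}$ and $2(1-\gamma)=1+x+\zeta/2$. So by Theorem~\ref{thm:alpha}, a given set of $n'$ vertices contains a member of $\cS_{k(x)}$ w.h.p. By Markov's inequality, w.h.p.\ at least half of all sets of $n'$ vertices do. Each member of $\cS_{k(x)}$ lies in at most a fraction $(n'/n)^{k(x)}$ of these sets. Hence
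\[
|\cS_{k(x)}|\geq\tfrac12(d^\gamma/2)^{k(x)}\geq\exp[\gamma(1+x)N-3\ell].
\]
It remains to note that $\gamma(1+x)\geq(1-x^2)/2-\zeta/2$.
\end{proof}

From now on we assume that $G$ has the properties in Lemmas~\ref{lem:free} and~\ref{lem:upper}. Lemma~\ref{lem:lower} will be invoked for finitely many $x$. The only other use of the randomness of $G$ is Proposition~\ref{prop:forbidden} below. Each of these properties is either monotone or fails with probability at most $e^{-N}$. So all our results hold as well in the model $G(n,m)$ used in~\cite{CE}, with $p=m/\binom n2$.

\section{Bounding the distribution of $X_t$}\label{sec:spread}

\subsection{The process stays spread out}

There are about $e^{N/2}$ independent sets of size close to $\ell$. The next proposition shows that none of them ever receives much more than its share of probability. Let $Y_0,Y_1,\dots$ be the subsequence of $X_0,X_1,\dots$ formed by the terms of size at most $k_1$.

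\begin{proposition}\label{prop:spread}
For every cooling schedule, every $t$ and every $\sigma\in\Omega$ with $|\sigma|>k_0$,
\[
\pr[X_t=\sigma]\le\lambda_t^{|\sigma|-k_0}e^{-N/2+4\delta N}.
\]
If the schedule is constant, the same bound holds for $\pr[Y_t=\sigma]$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:spread}}

We dominate the law of $X_t$ by a combination of two measures on $\Omega$. The first is $g_\lambda(\sigma)=\lambda^{|\sigma|-k_0}$, which satisfies $g_\lambda P_\lambda=g_\lambda$. The second is $\psi(\sigma)=\psi_{|\sigma|}$, where
\[
\psi_j=\prod_{i=j+1}^{k_0}\frac{F_i}{8k_0}\quad\mbox{for }j\le k_0,\qquad\psi_j=0\quad\mbox{for }j>k_0 .
\]
By~\eqref{eq:Fj}, each factor in the product is at least $4$. Moreover, by~\eqref{eq:scales},
\begin{equation}\label{eq:psi0}
\ln\psi_0\geq k_0\ln\frac d{8L}-\frac{q\ell^2}2\geq\frac N2-3\delta N .
\end{equation}

\begin{lemma}\label{lem:psi}
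Let $\kappa=(k_0+1)/n$ and $1\le\lambda\le\lambda'$. Then, pointwise on $\Omega$,
\[
\psi P_\lambda\le(1-\kappa)\psi+\kappa g_\lambda\qquad\mbox{and}\qquad
g_\lambda\le g_{\lambda'}+(1/\lambda-1/\lambda')\psi .
\]
\end{lemma}
\begin{proof}
Let $|\sigma|=j$ and $u=|F(\sigma)|$. Comparing the flow into and out of $\sigma$ gives
\[
n(\psi P_\lambda-\psi)(\sigma)=j\psi_{j-1}+u\psi_{j+1}/\lambda-(u+j/\lambda)\psi_j,
\]
where the first term is absent if $j=0$. Suppose that $j\le k_0$. Then $u\geq F_j/2$, so $j\psi_{j-1}\le F_j\psi_j/8\le u\psi_j/4$. Also $\psi_{j+1}\le\psi_j/4$. Hence the right-hand side is at most $-u\psi_j/2\le-(k_0+1)\psi_j$. For $j=k_0+1$ it equals $k_0+1\le(k_0+1)g_\lambda(\sigma)$, and for larger $j$ it vanishes. This proves the first inequality.

The second one is clear for $j\geq k_0$. For $j=k_0-m$ with $m\geq1$ it follows from $\lambda^{-m}-\lambda'^{-m}\le m(1/\lambda-1/\lambda')$ and $m\le4^m\le\psi_j$.
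\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Let $\mu_t$ be the law of $X_t$. We construct $a_t,c_t\geq0$ with $\mu_t\le a_t\psi+c_tg_{\lambda_t}$, starting from $a_0=1/\psi_0$ and $c_0=0$. The first part of Lemma~\ref{lem:psi} gives
\[
\mu_{t+1}\le(1-\kappa)a_t\psi+(c_t+\kappa a_t)g_{\lambda_t}.
\]
By the second part we may therefore take
\[
c_{t+1}=c_t+\kappa a_t,\qquad a_{t+1}=(1-\kappa)a_t+(1/\lambda_t-1/\lambda_{t+1})c_{t+1}.
\]
Then $a_{t+1}+c_{t+1}\le(a_t+c_t)\exp(1/\lambda_t-1/\lambda_{t+1})$, and so $a_t+c_t\le e/\psi_0$ for all $t$. As $\psi(\sigma)=0$ for $|\sigma|>k_0$, the bound follows from~\eqref{eq:psi0}.

For a constant schedule, $(Y_t)$ is a Markov chain on the independent sets of size at most $k_1$, and it is reversible with respect to the restriction of $g_\lambda$. From any state of size at most $k_0$ it moves according to $P_\lambda$. Thus the first part of Lemma~\ref{lem:psi} holds for its transition matrix too, and the same induction applies.
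\end{proof}

\section{Proof of Theorem~\ref{thm:expansion}}\label{sec:expansion}

A \emph{walk} is a sequence of independent sets in which consecutive terms differ in one vertex. Let $y_1,\dots,y_{k_0}$ be the first $k_0$ vertices chosen by the random greedy algorithm, and let $Z=\{y_1,\dots,y_{k_0}\}$. By Lemma~\ref{lem:free} these vertices exist, and for $j\le k_0$ and any $v_1,\dots,v_j$,
\begin{equation}\label{eq:greedy}
\pr[y_1=v_1,\dots,y_j=v_j]\le\prod_{i=1}^j\frac2{F_{i-1}} .
\end{equation}
We route every independent set to the random set $Z$.

\begin{proposition}\label{prop:walks}
For each $\sigma\in\cS_{k_0}$ there is a random walk $W_\sigma$ from $\sigma$ to $Z$ such that the following holds.
\begin{enumerate}
\item $W_\sigma$ has at most $2rk_0$ steps and visits only sets of size at least $k_0-b-1$.
\item For each $\tau\in\Omega$, the expected number of visits of $W_\sigma$ to $\tau$, summed over all $\sigma\in\cS_{k_0}$, is at most $e^{O(\delta N)}$.
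\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:expansion} (assuming Proposition~\ref{prop:walks})]
Given $\sigma\in\Omega$, first walk to some $\sigma'\in\cS_{k_0}$ using deletions only or insertions only. Lemma~\ref{lem:free} guarantees that the insertions are possible. Then follow $W_{\sigma'}$.

We count the sets $\sigma$ for which the first part of this walk visits a given $\tau$. Either $\sigma\subseteq\tau$ and $|\tau|\le k_0$, which leaves at most $2^\ell$ choices. Or $\sigma\supseteq\tau$ and $|\tau|\geq k_0$. In that case fix a subset $\tau'\subseteq\tau$ of size $k_0$. Then $\sigma\setminus\tau'$ has at most $2\ell$ elements and lies in $F(\tau')$, and $|F(\tau')|\le2F_{k_0}\le4\ell d^{2\delta}/L$. This leaves at most $d^{4\delta\ell}=e^{4\delta N}$ choices.

In particular, each member of $\cS_{k_0}$ serves as $\sigma'$ at most $e^{O(\delta N)}$ times. By Proposition~\ref{prop:walks}, the expected number of uses of any given step by all the walks together is therefore at most $e^{O(\delta N)}$.

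Set $\bar f=\Erw[f(Z)]$. The walk from $\sigma$ has at most $n^2$ steps. So by the Cauchy--Schwarz inequality,
\[
(f(\sigma)-\bar f)^2\le\Erw[(f(\sigma)-f(Z))^2]\le n^2\,\Erw\sum(f(\tau)-f(\tau'))^2,
\]
where the sum runs over the steps $(\tau,\tau')$ of the walk. If $|\sigma|=j$, then all sets on the walk have size at least $\min\{j,k_0-b-1\}\geq\min\{j,(1-4\delta)\ell\}$. Summing over $\sigma\in\cS_j$ proves the theorem.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:walks}}

List the elements of $\sigma$ as $x_1,\dots,x_{k_0}$ in a uniformly random order, independently of $y=(y_1,\dots,y_{k_0})$. The walk consists of rounds $s=1,\dots,r$. At the start of round $s$ the current set is
\[
\{y_i:i\le(s-1)b\}\cup\{x_i:i>(s-1)b\}.
\]
The round has three phases.
\begin{description}
\item[Phase 1.] Delete the vertices $x_i$ with $(s-1)b<i\le sb$, one at a time.
\item[Phase 2.] For $i=sb+1,\dots,k_0$ in turn, \emph{replace} $x_i$. That is, delete it, and insert a new $x_i$ chosen uniformly from
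\[
F\big(\{y_1,\dots,y_{sb}\}\cup\{x_h:h>sb,\ h\neq i\}\big).
\]
\item[Phase 3.] Insert the vertices $y_i$ with $(s-1)b<i\le sb$, in increasing order of $i$.
\end{description}
By Lemma~\ref{lem:free}, there are at least $F_{k_0}/2$ choices for each new $x_i$. After Phase~2, each remaining $x_i$ is distinct from $y_1,\dots,y_{sb}$ and adjacent to none of them. So all sets visited are independent, and the walk ends at $Z$. The first assertion is clear from the construction.

For the second assertion, note that the sequence of operations does not depend on $\sigma$ or on the random choices. Fix a moment of the walk. Suppose that by then $j$ of the $y_i$ have been inserted, $R$ replacements have been completed, and the current set has size $k_0-m$. Thus $0\le m\le b+1$, and there have been $j+m+R$ deletions.

Condition on $y$. Define the \emph{mass} of a tuple of vertices as the probability that it is the tuple of the $x_i$ currently present, summed over all $\sigma\in\cS_{k_0}$. Initially every mass is at most $1/k_0!$. A deleted vertex lies in $F(S)$, where $S$ is the set left after the deletion. Hence a deletion multiplies the maximal mass by at most
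\[
\Delta=2F_{k_0-b-1}.
\]
An insertion in Phase~2 multiplies it by at most $2/F_{k_0}$, and Phase~3 does not affect it. Since $2\Delta/F_{k_0}=4e^{q(b+1)}\le8e^{qb}$, at our fixed moment every mass is at most
\[
\frac1{k_0!}\,\Delta^{j+m}(8e^{qb})^R,
\]
whatever the value of $y$.

Now let $\tau$ have size $k_0-m$. There are $(k_0-m)!$ ways to assign its elements to $y_1,\dots,y_j$ and to the $x_i$ that are present. We average over $y$, using~\eqref{eq:greedy} and the identity $2\Delta/F_{i-1}=4e^{qb-q(k_0-i)}$. The probability of being at $\tau$ at this moment, summed over $\sigma$, is thus at most
\begin{equation}\label{eq:load}
\frac{(k_0-m)!}{k_0!}\Delta^m\;\cdot\;8^R\,4^je^{qbj}\;\cdot\;\exp\Big[q\Big(bR-\sum_{i=1}^j(k_0-i)\Big)\Big].
\end{equation}
The first factor is at most $(4n/\ell)^m\le d^{b+1}\le e^{2\delta N}$. The second is $e^{O(\delta N)}$, because $R\le rk_0\le2\ell/\delta\le\delta N$, $j\le\ell$ and $qb\ell\le\delta N$.

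For the third factor, a completed round $s$ contributes $b(k_0-sb)$ to $bR$. It contributes at least as much to the sum, since it accounts for $b$ indices $i\le sb$. The current round contributes at most $bk_0$ to $bR$. So the third factor is at most $e^{qbk_0}\le e^{\delta N}$.

Hence~\eqref{eq:load} is at most $e^{O(\delta N)}$. Summing over the at most $2rk_0+1\le n^2$ moments completes the proof.\qed

\section{Proof of Theorem~\ref{thm:clusters}}\label{sec:clusters}

Let $\sigma_1,\dots,\sigma_m$ be independent sets with sizes in $[k_1,2\ell]$, and write $U_i=\sigma_1\cup\dots\cup\sigma_i$. We call the sequence a \emph{ladder} of length $m$ if
\[
b<|\sigma_i\setminus U_{i-1}|\le2b\qquad\mbox{for }2\le i\le m.
\]
This is the configuration introduced by Wein~\cite{Wein}. Let $m^*=\lceil3/\delta^2\rceil+1$. In a ladder of length $m\le m^*$ we have $|U_m|\le2\ell+2bm^*\le\ell/\delta^2$. Consequently,
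\begin{equation}\label{eq:subsets}
U_m\mbox{ has at most }\big(e/(2\delta^2)\big)^{2\ell}\le L^{2\ell}\mbox{ subsets of size at most }2\ell .
\end{equation}
Note also that $en/b\le d$ by~\eqref{eq:scales}.

\begin{proposition}\label{prop:forbidden}
With probability at least $1-e^{-N}$ the random graph has no ladder of length $m^*$.
\end{proposition}
\begin{proof}
We use the first moment method. There are at most $(en/2\ell)^{2\ell}\le e^{2N}$ choices for $\sigma_1$. Suppose that $\sigma_1,\dots,\sigma_{i-1}$ and $a=|\sigma_i\setminus U_{i-1}|$ are given. There are at most $L^{2\ell}$ choices for $\sigma_i\cap U_{i-1}$ and at most $(en/b)^a\le d^a$ choices for $\sigma_i\setminus U_{i-1}$.

The number of pairs with one vertex in each of these two sets is at least $a(k_1-2b)\geq(1+2\delta)a\ell$. All of them must be non-edges, which has probability at most $d^{-(1+2\delta)a}$. Different indices $i$ give disjoint collections of pairs. So each $i\geq2$ contributes to the expected number of ladders a factor of at most
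\[
L^{2\ell}\sum_{b<a\le2b}d^{-2\delta a}\le bL^{2\ell}e^{-2\delta^2N}\le e^{-\delta^2N}.
\]
Here we used $a>\delta\ell$ and $\delta^2N=\ell L^{1/5}$. The expected number of ladders of length $m^*$ is thus at most $e^{2N-3N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clusters}]
Assume that there is no ladder of length $m^*$, and let $\cC$ be a cluster. Take a longest ladder $\sigma_1,\dots,\sigma_m$ with all terms in $\cC$. Then $1\le m<m^*$.

Suppose that some $\tau\in\cC$ has more than $b$ vertices outside $U_m$. Go from $\sigma_1$ to $\tau$ within $\cC$ by steps of Hamming distance at most $b$. The first set on the way with more than $b$ vertices outside $U_m$ has at most $2b$ of them. It extends the ladder, which is a contradiction.

So every member of $\cC$ consists of a subset of $U_m$ and at most $b$ further vertices. By~\eqref{eq:subsets}, $|\cC|\le L^{2\ell}d^b\le e^{2\delta N}$.
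\end{proof}

From now on we assume the conclusion of Theorem~\ref{thm:clusters}, and we record two consequences. Let $\cB$ be the union of the clusters that meet $\cS_{k(\eps)}$. As we can delete vertices one at a time, $\cB$ contains every independent set of size at least $k(\eps)$. By Lemma~\ref{lem:upper},
\begin{equation}\label{eq:B}
|\cB|\le\exp[(1-\eps^2)N/2+2\delta N].
\end{equation}
By the definition of a cluster, \emph{a process that changes one vertex at a time can enter $\cB$ only through $\cB\cap\cS_{k_1}$.} The second consequence is that every cluster is a trap.

\begin{lemma}\label{lem:trap}
Run simulated annealing with any cooling schedule from $X_0=\sigma$, and let $h$ be an integer with $k_1\le h<|\sigma|$. The probability of visiting a set of size $h$ within $t$ steps is at most $t\,e^{2\delta N}\lambda_0^{h-|\sigma|}$.
\end{lemma}
\begin{proof}
Let $\nu_s(\tau)$ be the probability that $X_s=\tau$ and that $X_0,\dots,X_s$ all have size at least $h$. We claim that
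\[
\nu_s(\tau)\le\lambda_0^{h-|\sigma|}\lambda_s^{|\tau|-h}.
\]
This holds for $s=0$. The right-hand side is invariant under $P_{\lambda_s}$, so it bounds $\nu_{s+1}$ if it bounds $\nu_s$. We may then replace $\lambda_s$ by $\lambda_{s+1}$, because $\nu_{s+1}(\tau)=0$ for $|\tau|<h$. This proves the claim.

The first set of size $h$ that is visited lies in the cluster of $\sigma$. The lemma follows by summing over the sets of size $h$ in this cluster and over $1\le s\le t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section $\lambda=d^\beta$ is constant. We write $P=P_\lambda$, $g=g_\lambda$ and
\[
\xi=(1+\beta)\delta .
\]
Thus $\lambda^{x\ell}=e^{\beta xN}$ and $\lambda^{\delta\ell}\le e^{\xi N}$. If $\lambda\le\Lambda$, then $\xi\le2L^{-1/15}$. The following consequence of Theorem~\ref{thm:expansion} is needed for both the upper and the lower bound. We prove it in Section~\ref{sec:occupation}.

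\begin{proposition}\label{prop:occupation}
Let $\ell\le h<k$ be integers with $\cS_k\neq\emptyset$, and write $h=(1+z)\ell$. Let $M$ be the number of times $t$ before the first visit to $\cS_k$ at which $|X_t|\le h$. Then
\[
\Erw[M]\le\frac{e^{O(\xi N)}}{|\cS_k|}\,\max_{0\le x\le z}\exp\Big[\Big(\frac{1-x^2}2+\beta x\Big)N\Big].
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} (assuming Proposition~\ref{prop:occupation})]
Write $\Phi=\Phi(\eps,\beta)$ and $\phi(x)=(\eps^2-x^2)/2+\beta x$. Since $\Phi\geq\max\{\eps^2/2,\beta\eps\}$, we have $1+\beta\le4\Phi/\eps^2$. In particular $\xi/\Phi\le4\delta/\eps^2$, which is as small as we wish if $d_0$ is large.

Fix a finite set $\cX\subset(0,\eps)$ that comes within $\eta\eps^2/16$ of every point of $[0,\eps]$. As $|\phi'|\le1+\beta$ on $[0,\eps]$, for each $\beta$ there is $x\in\cX$ with
\begin{equation}\label{eq:grid}
\phi(x)\geq(1-\eta/4)\Phi .
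\end{equation}
Fix $\zeta>0$ such that $7\zeta\le\eta\eps^2/8$ and $6\zeta\le(\eps^2-x^2)/2$ for all $x\in\cX$. We assume the conclusion of Lemma~\ref{lem:lower}, with this $\zeta$, at every point of $\cX\cup\{\eps\}$. None of these choices depends on $\beta$.

\medskip\noindent\emph{The upper bound.}
Apply Proposition~\ref{prop:occupation} with $k=k(\eps)$ and $h=k-1$. Then $M=T_\eps$ and $z\le\eps$. Hence
\[
\ln\Erw[T_\eps]\le(\Phi+\zeta+O(\xi))N\le(1+\eta/2)\Phi N .
\]
Together with Markov's inequality this gives the upper bounds in both parts.

\medskip\noindent\emph{The lower bound for $\lambda\le\Lambda$.}
In this range $\xi$ is negligible compared to $\zeta$. Take $x\in\cX$ satisfying~\eqref{eq:grid}, so that $k_1<k(x)<k(\eps)$. We first show that the position of the process at time $T_x$ is well spread over $\cS_{k(x)}$.

Let $M$ be the number of times $t<T_x$ with $|X_t|\le k_1$. Proposition~\ref{prop:occupation} with $h=k_1$ and $k=k(x)$ gives $\Erw[M]\le\exp[(x^2/2+2\zeta)N]$. So with probability $1-o(1)$,
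\[
M\le s_0:=\exp[(x^2/2+3\zeta)N].
\]
Define the measure
\[
\nu(\sigma)=\pr[X_{T_x}=\sigma,\ M\le s_0].
\]
If $X_{T_x}=\sigma$, then $Y_{M-1}$ has size $k_1$ and lies in the cluster of $\sigma$. We take a union bound over the value of $M$ and over the members of this cluster. By Theorem~\ref{thm:clusters} and Proposition~\ref{prop:spread},
\[
\nu(\sigma)\le s_0\,e^{2\delta N}\lambda^{k_1-k_0}e^{-N/2+4\delta N}\le\theta:=\exp[((x^2-1)/2+4\zeta)N].
\]
By~\eqref{eq:B}, the process is therefore unlikely to be in a useful cluster at time $T_x$:
\[
\nu(\cB)\le\theta|\cB|\le\exp[((x^2-\eps^2)/2+5\zeta)N]\le e^{-\zeta N}.
\]

Furthermore, $\nu$ is supported on $\cS_{k(x)}$. So it is bounded by the invariant measure $\tau\mapsto\theta\lambda^{|\tau|-k(x)}$, and the same is true of $\nu P^s$ for every $s$. Hence
\[
\nu P^s(\cB\cap\cS_{k_1})\le\theta|\cB|\lambda^{k_1-k(x)}\le\exp[(6\zeta-\phi(x))N].
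\]
If $X_{T_x}\notin\cB$, then the process visits $\cB\cap\cS_{k_1}$ between the times $T_x$ and $T_\eps$. The strong Markov property now yields
\[
\pr[T_\eps\le t]\le\pr[M>s_0]+\nu(\cB)+t\exp[(6\zeta-\phi(x))N].
\]
For $t=\exp[(1-\eta/2)\Phi N]$ the last term is at most $e^{-\zeta N}$, by~\eqref{eq:grid} and the choice of $\zeta$. This proves the lower bounds in both parts for $\lambda\le\Lambda$.

\medskip\noindent\emph{The lower bound on the expectation for $\lambda>\Lambda$.}
Again take $x$ as in~\eqref{eq:grid}. By Lemma~\ref{lem:lower} and~\eqref{eq:B} there is a set $\sigma\in\cS_{k(x)}\setminus\cB$. For any set of $j\le2\ell$ vertices, the probability that $j$ consecutive steps draw exactly these vertices is
\begin{equation}\label{eq:steer}
j!/n^j\geq(j/en)^j\geq(2\ell/en)^{2\ell}\geq e^{-2N}.
\end{equation}
So with probability at least $e^{-2N}$ the process goes straight to $\sigma$. By Lemma~\ref{lem:trap} with $h=k_1$, it then stays in the cluster of $\sigma$ for $\exp[(\beta x-O(\xi))N]$ steps with probability at least $1/2$. This cluster is disjoint from $\cB$. Since $\beta x\geq\phi(x)-1$ and $\Phi\geq\eps L^{1/3}$, we obtain
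\[
\ln\Erw[T_\eps]\geq(\phi(x)-4-O(\xi))N\geq(1-\eta)\Phi N.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:occupation}}\label{sec:occupation}

Let $\langle f,f'\rangle=\sum_\sigma g(\sigma)f(\sigma)f'(\sigma)$. The Dirichlet form of the process is
\[
\cE(f)=\langle f,f-Pf\rangle=\frac1n\sum_{\sigma\to\tau}g(\sigma)(f(\sigma)-f(\tau))^2 .
\]
We have $j-\min\{j,(1-4\delta)\ell\}\le\max\{j-\ell,0\}+4\delta\ell$. So Theorem~\ref{thm:expansion} implies that for all $f$ and $j$,
\begin{equation}\label{eq:poincare}
\sum_{\sigma\in\cS_j}g(\sigma)(f(\sigma)-\bar f)^2\le e^{O(\xi N)}\lambda^{\max\{j-\ell,0\}}\,\cE(f).
\end{equation}

Let $D=\{\sigma\in\Omega:|\sigma|\le h\}$, and let $A$ denote the maximum in the statement of the proposition. Lemma~\ref{lem:upper} shows that
\[
g(D)\le e^{O(\xi N)}A\qquad\mbox{and}\qquad\lambda^{h-\ell}=e^{\beta zN}\le A/|\cS_k| .
\]
Suppose that $f$ vanishes on $\cS_k$. Then~\eqref{eq:poincare} with $j=k$ gives $\bar f^2\le e^{O(\xi N)}\cE(f)/|\cS_k|$. Using $f^2\le2(f-\bar f)^2+2\bar f^2$ and summing~\eqref{eq:poincare} over $j\le h$, we get
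\begin{equation}\label{eq:killed}
\sum_{\sigma\in D}g(\sigma)f(\sigma)^2\le K\,\cE(f),\qquad\mbox{where}\quad K=e^{O(\xi N)}A/|\cS_k|\geq1 .
\end{equation}

For $\sigma,\tau\in D$ let $Q(\sigma,\tau)$ be the probability that, from $\sigma$, the first visit to $D\cup\cS_k$ at a positive time is to $\tau$. Reversing paths shows that $Q$ is self-adjoint with respect to $g$. Given $f:D\to\mathbb R$, extend it by $0$ on $\cS_k$, and extend it to the remaining states so that $Pf=f$ there. Then $Pf=Qf$ on $D$, and so
\[
\cE(f)=\sum_{\sigma\in D}g(\sigma)f(\sigma)\big(f(\sigma)-Qf(\sigma)\big).
\]
By~\eqref{eq:killed}, the largest eigenvalue of $Q$ is at most $1-1/K$. As $Q$ has non-negative entries, this eigenvalue is its operator norm. Hence, with $\rho=g(D)/g(\emptyset)$,
\[
\pr[M>s]=(Q^s\mathbf 1)(\emptyset)\le\sqrt\rho\,e^{-s/K}.
\]
Summing the smaller of $1$ and this bound over $s\geq0$ gives $\Erw[M]\le1+K(1+\ln\rho)$. Finally, $\ln\rho\le n\ln(2\lambda)\le e^{O(\xi N)}$.\qed

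\section{Proof of Theorem~\ref{thm:annealing}}\label{sec:annealing}

If $T_\eps\le t$, then $X_s\in\cB\cap\cS_{k_1}$ for some $1\le s\le t$. So for $\lambda_t\le\Lambda$, Proposition~\ref{prop:spread} and~\eqref{eq:B} give
\begin{equation}\label{eq:tail}
\pr[T_\eps\le t]\le t\,|\cB|\,\Lambda^{k_1-k_0}e^{-N/2+4\delta N}\le t\exp[-(\eps^2/2-O(L^{-1/15}))N].
\end{equation}
This is the first assertion.

For the second one we may assume that $\eta<\eps^2/2$. Let $t^*=\lceil\exp[(\eps^2-\eta)N/2]\rceil$. If $\lambda_{t^*}\le\Lambda$, then~\eqref{eq:tail} yields $\Erw[T_\eps]\geq t^*/2$, as required. So suppose that $\lambda_{t^*}>\Lambda$. We show that the process may then be caught in a useless cluster for a very long time.

By Lemma~\ref{lem:lower} and~\eqref{eq:B} there is $\sigma\in\cS_{k(\eps/2)}\setminus\cB$. Let $t_1\le t^*$ be the first time with $\lambda_{t_1}>d^{8/\eps}$. Put
\[
t_0=\max\{0,t_1-\lfloor2\ell\rfloor\},\qquad t_2=t_0+2\lfloor2\ell\rfloor\geq t_1 .
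\]
We have $\pr[T_\eps>t_0]\geq1/2$, trivially if $t_0=0$ and by~\eqref{eq:tail} otherwise.

Consider the event that from time $t_0$ on the process deletes all its vertices in consecutive steps, then inserts those of $\sigma$, and then stays at $\sigma$ until time $t_2$. Any deletions take place before time $t_1$, at fugacity at most $d^{8/\eps}$. By Lemma~\ref{lem:free}, at least half of all vertices have a neighbour in $\sigma$, so each step spent at $\sigma$ has probability at least $1/2$. By~\eqref{eq:steer}, the event has conditional probability at least
\[
e^{-4N}d^{-16\ell/\eps}2^{-4\ell}=e^{-O(N/\eps)},
\]
whatever happened before $t_0$.

Now apply Lemma~\ref{lem:trap} twice. From time $t_2$ on the fugacity exceeds $d^{8/\eps}$. So with probability $1-o(1)$ the size stays above $k(\eps/4)$ for the next $t^*\le e^N$ steps. After that the fugacity exceeds $\Lambda$. So with probability $1-o(1)$ the size stays above $k_1$ for a further $\exp(\eps L^{1/3}N/5)$ steps. All this time the process is in the cluster of $\sigma$. Therefore
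\[
\Erw[T_\eps]\geq\exp[(\eps L^{1/3}/5-O(1/\eps))N]\geq e^N,
\]
which completes the proof.\qed

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}

Let $\mu_s$ be the law of the chain at time $s$. By~\eqref{eq:greedy}, the first $k_0$ greedy vertices form any given set with probability at most $k_0!\prod_{i=1}^{k_0}(2/F_{i-1})\le1/\psi_0$. An independent set has at most $2^{2\ell}$ subsets. So by~\eqref{eq:psi0},
\[
\mu_0(\sigma)\le e^{-N/2+4\delta N}\quad\mbox{for all }\sigma,\qquad\mu_0(\sigma)=0\quad\mbox{if }|\sigma|<k_0 .
\]
Thus $\mu_0(\sigma)\le e^{-N/2+(4\delta+\gamma)N}\lambda^{|\sigma|-k_0}e^{H(\sigma)}$. Every step preserves the right-hand side. Hence for all $s$,
\[
\mu_s(\sigma)\le e^{-N/2+(4\delta+2\gamma)N}\lambda^{|\sigma|-k_0}.
\]

If $T_\eps\le t$, then the chain either starts in $\cB$ or enters it at some time $1\le s\le t$. In the second case the preceding state has size less than $k_1$, as otherwise it would lie in the same cluster. So the state at time $s$ has size less than $k_1+b\le k_0+8\delta\ell$. It follows that
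\[
\pr[T_\eps\le t]\le(t+1)\,|\cB|\,e^{-N/2+(4\delta+2\gamma)N}\Lambda^{8\delta\ell}.
\]
Since $\Lambda^{\delta\ell}=\exp(L^{-1/15}N)$, the theorem follows from~\eqref{eq:B}.\qed

\section{Proof of Corollary~\ref{cor:mixing}}\label{sec:mixing}

We keep the notation of Section~\ref{sec:main}. Summing~\eqref{eq:poincare} over $j\le2\ell$ shows that the second largest eigenvalue of $P$ is at most $1-\exp[-(\beta+O(\xi))N]$.

To bound the smallest eigenvalue, fix a non-isolated vertex $v$. Let $\Omega'$ consist of the independent sets that contain a non-isolated vertex. For $\sigma\in\Omega'$ we have $P(\sigma,\sigma)\geq1/n$. The map $\sigma\mapsto\sigma^+=\sigma\cup\{v\}$ is an injection from $\Omega\setminus\Omega'$ into $\Omega'$, and $g(\sigma)\le g(\sigma^+)$. Using $f(\sigma)^2\le2(f(\sigma)+f(\sigma^+))^2+2f(\sigma^+)^2$, we get
\[
\langle f,f+Pf\rangle\geq\frac2n\sum_{\sigma\in\Omega'}g(\sigma)f(\sigma)^2+\frac1n\sum_{\sigma\notin\Omega'}g(\sigma)(f(\sigma)+f(\sigma^+))^2\geq\frac{\langle f,f\rangle}{2n}.
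\]
So all eigenvalues are at least $-1+1/(2n)$.

A reversible chain with absolute spectral gap $\gamma_*$ and smallest stationary probability $\pi_{\min}$ satisfies $T_{\rm mix}\le\lceil\gamma_*^{-1}\ln(e/\pi_{\min})\rceil$; see~\cite[Section~12.2]{LP}. As $\pi_{\min}\geq(2\lambda)^{-n}$, we obtain $\ln T_{\rm mix}\le(\beta+O(\xi))N$. This is the upper bound.

For the lower bound let $x=1-\eta/2$. By Lemma~\ref{lem:lower}, $|\cS_{k(x)}|>e^{2\delta N}$. So at least two clusters meet $\cS_{k(x)}$, and one of them, say $\cC$, has stationary probability at most $1/2$. Start the process in $\cC\cap\cS_{k(x)}$. By Lemma~\ref{lem:trap} with $h=k_1$, it leaves $\cC$ within $t$ steps with probability at most $t\exp[-(\beta x-O(\xi))N]$. This is $o(1)$ for $t\le\exp[(\beta-\eta(1+\beta))N]$. At all such times the distance from the stationary distribution is at least $1/2-o(1)>1/e$.\qed

\begin{thebibliography}{99}

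\bibitem{BE} B.~Bollob\'as, P.~Erd\H os: Cliques in random graphs. Math.\ Proc.\ Cambridge Philos.\ Soc.\ {\bf 80} (1976) 419--427.

\bibitem{Bouchaud} J.-P.~Bouchaud: Weak ergodicity breaking and aging in disordered systems. J.\ Phys.\ I France {\bf 2} (1992) 1705--1713.

\bibitem{CCCYZ} X.~Chen, Z.~Chen, Z.~Chen, Y.~Yin, X.~Zhang: Rapid mixing on random regular graphs beyond uniqueness. arXiv:2504.03406.

\bibitem{CMRW} Z.~Chen, D.~Mikulincer, D.~Reichman, A.~S.~Wein: Time lower bounds for the Metropolis process and simulated annealing. arXiv:2312.13554.

\bibitem{CMZ} Z.~Chen, E.~Mossel, I.~Zadik: Almost-linear planted cliques elude the Metropolis process. Random Structures Algorithms {\bf 66} (2025) e21274.

\bibitem{CE} A.~Coja-Oghlan, C.~Efthymiou: On independent sets in random graphs. Random Structures Algorithms {\bf 47} (2015) 436--486. arXiv:1007.1378.

\bibitem{CHH} A.~Coja-Oghlan, A.~Haqshenas, S.~Hetterich: Walksat stalls well below satisfiability. SIAM J.\ Discrete Math.\ {\bf 31} (2017) 1160--1173.

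\bibitem{Frieze} A.~M.~Frieze: On the independence number of random graphs. Discrete Math.\ {\bf 81} (1990) 171--175.

\bibitem{GS} D.~Gamarnik, M.~Sudan: Limits of local algorithms over sparse random graphs. Ann.\ Probab.\ {\bf 45} (2017) 2353--2376.

\bibitem{GM} G.~R.~Grimmett, C.~J.~H.~McDiarmid: On colouring random graphs. Math.\ Proc.\ Cambridge Philos.\ Soc.\ {\bf 77} (1975) 313--324.

\bibitem{HS} B.~Huang, M.~Sellke: Strong low degree hardness for stable local optima in spin glasses. arXiv:2501.06427.

\bibitem{JLR} S.~Janson, T.~{\L}uczak, A.~Ruci\'nski: Random Graphs. Wiley, 2000.

\bibitem{Jerrum} M.~Jerrum: Large cliques elude the Metropolis process. Random Structures Algorithms {\bf 3} (1992) 347--359.

\bibitem{Karp} R.~M.~Karp: The probabilistic analysis of some combinatorial search algorithms. In: Algorithms and Complexity, Academic Press, 1976, 1--19.

\bibitem{LP} D.~A.~Levin, Y.~Peres: Markov Chains and Mixing Times, 2nd edition. AMS, 2017.

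\bibitem{RV} M.~Rahman, B.~Vir\'ag: Local algorithms for independent sets are half-optimal. Ann.\ Probab.\ {\bf 45} (2017) 1543--1577.

\bibitem{Schiller} L.~Schiller: Glauber dynamics for antiferromagnetic spin systems on $G(n,d/n)$: rapid mixing up to uniqueness for colorings and beyond uniqueness for Potts and hard-core. arXiv:2611.12444.

\bibitem{Sinclair} A.~Sinclair: Improved bounds for mixing rates of Markov chains and multicommodity flow. Combin.\ Probab.\ Comput.\ {\bf 1} (1992) 351--370.

\bibitem{Wein} A.~S.~Wein: Optimal low-degree hardness of maximum independent set. Math.\ Stat.\ Learn.\ {\bf 4} (2022) 221--251.

\end{thebibliography}

\end{document}
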